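\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\vol}{vol}

\numberwithin{equation}{subsection}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{exa}[subsection]{Example}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\K}{\mathbb K}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\bir}{\dashrightarrow}

\title{Boundedness of rationally connected fibrations}
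\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Birkar's boundedness theorem for Fano type fibrations to fibrations with rationally connected general fibres. Let $(X,B)$ be a projective $\eps$-lc pair of given dimension and let $f\colon X\to Z$ be such a fibration. We show that $X$ is bounded as soon as $f^*A-(K_X+B)$ is nef for a very ample divisor $A$ of bounded degree on $Z$. The case where $Z$ is a point proves, in every dimension, the conjecture of M$^{\rm c}$Kernan and Prokhorov on rationally connected varieties with nef anti-log canonical divisor.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section{\bf Introduction}

The ground field is algebraically closed of characteristic zero.

Birkar \cite[Theorem 1.2]{B-FT} proved the following relative form of the BAB conjecture. Let $(X,B)$ be a projective $\eps$-lc pair of dimension $d$ and let $f\colon X\to Z$ be a contraction. Suppose that $K_X+B\sim_\R f^*L$, that $-K_X$ is big over $Z$, and that $A-L$ is ample for a very ample divisor $A$ with $A^{\dim Z}\le r$. He calls this a \emph{$(d,r,\eps)$-Fano type fibration}, and shows that $X$ lies in a bounded family.

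The general fibres of a Fano type fibration are rationally connected \cite{Zhang}. Many rationally connected log Calabi-Yau pairs are not of Fano type, rational elliptic surfaces being the first example. This suggests a question:

\medskip
{\it Does the theorem hold if we only assume that the general fibres are rationally connected?}
\medskip

We show that it does. We also replace the Calabi-Yau condition by a nefness condition.

\bigskip
{\textbf{\sffamily{Boundedness of rationally connected fibrations.}}}
The next definition is modelled on \cite[Definition 1.1]{B-FT}.

\begin{defn}\label{d-rc}
Fix natural numbers $d,r$ and a real number $\eps>0$. A pair $(X,B)$ together with a contraction $f\colon X\to Z$ is a \emph{$(d,r,\eps)$-rationally connected fibration} if
\begin{itemize}
\item $(X,B)$ is projective and $\eps$-lc, and $\dim X=d$,
\item the general fibres of $f$ are rationally connected,
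\item $Z$ carries a very ample divisor $A$ with $A^{\dim Z}\le r$, and
\item $f^*A-(K_X+B)$ is nef.
\end{itemize}
\end{defn}

Every $(d,r,\eps)$-Fano type fibration satisfies these conditions. So the next two theorems contain \cite[Theorems 1.2 and 1.3]{B-FT}.

\begin{thm}\label{t-main}
For given $d,r,\eps$, the total spaces $X$ of the $(d,r,\eps)$-rationally connected fibrations $(X,B)\to Z$ form a bounded family.
\end{thm}

\begin{thm}\label{t-log}
Fix $d,r,\eps$ and a real number $\delta>0$. Let $(X,B)\to Z$ run through the $(d,r,\eps)$-rationally connected fibrations, and let $\Delta$ run through the $\R$-divisors $0\le\Delta\le B$ whose non-zero coefficients are at least $\delta$. Then the $(X,\Delta)$ are log bounded.
\end{thm}

{\textbf{\sffamily{The conjecture of M$^{\rm c}$Kernan and Prokhorov.}}}
Taking $Z$ to be a point settles a conjecture from \cite{MP}, in the stronger form where the coefficients of the boundary are arbitrary.

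\begin{cor}\label{c-MP}
Fix $d$ and $\eps>0$. The rationally connected projective varieties $X$ of dimension $d$ which carry a boundary $B$ with $(X,B)$ $\eps$-lc and $-(K_X+B)$ nef form a bounded family.
\end{cor}

For surfaces this is due to Alexeev \cite{Alexeev}. Boundedness \emph{up to isomorphism in codimension one} was proved in all dimensions by Birkar \cite[Theorem 1.6]{B-sing}, following \cite{BDS,HJ}. Recently F.~Xu \cite[Theorem 1.4]{FXu} obtained actual boundedness when $N(K_X+B)\sim0$ for a fixed $N$, assuming the existence of good minimal models. His proof goes through the cone conjecture.

Over bases of positive dimension, the closest results are those of Jiang, Jiao and Zhu \cite{JJZ}. They consider log Calabi-Yau fibrations equipped with a relatively ample integral divisor of bounded volume on the general fibres. They prove boundedness in codimension one, and boundedness if moreover the coefficients lie in a fixed finite set of rational numbers and the general fibres have irregularity zero.

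Theorem \ref{t-main} assumes no polarisation on the fibres, no bound on the index and no condition on the coefficients. Its proof uses neither abundance nor the cone conjecture. The bounds it gives are not explicit.

\bigskip
{\textbf{\sffamily{About the proof.}}}
Take an ample divisor $H$ on $X$. Using \cite{B-FT,B-sing} and induction on dimension, we find a bounded birational model on which $H$ is a positive combination of pseudo-effective Cartier divisors of bounded degree. This step follows the strategy of \cite{BDS,B-sing}, and a related induction appears in \cite{FXu}. The variety $X$ is the ample model of this combination. However, the combination may be arbitrarily close to the boundary of the pseudo-effective cone, where the finiteness of models of \cite{BCHM} does not apply.

We therefore prove that the MMP with scaling terminates \emph{uniformly} on bounded varieties (Proposition \ref{p-key}). Each step of such an MMP produces valuations of bounded log discrepancy with arbitrarily prescribed fractional parts (Theorem \ref{t-torus} and Proposition \ref{p-cover}). On the other hand, asymptotic vanishing orders along valuations of bounded log discrepancy have only countably many limits (Lemma \ref{l-limits}). Together these facts force each step to change a multiplier ideal, and the ideal can only change a bounded number of times.

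Some related work should be mentioned. For a single klt pair with rational boundary, termination with scaling is proved by Hacon and Wang \cite{HW}, and existence of minimal models is treated in \cite{OAI}. We need uniformity and real coefficients, and do not use these results. Kim \cite{Kim} used multiplier ideals to study termination under a bound on Cartier indices. Theorem \ref{t-torus} is an equivariant relative of the boundedness of minimal log discrepancies, for which see Landi \cite{Landi}, and see Li and Zhou \cite{LZ} for an approach through curves on Fano orbifolds.

\section{\bf Further results and remarks}

{\textbf{\sffamily{Generalised pairs.}}}
We will deduce Theorems \ref{t-main} and \ref{t-log} from the following extension of \cite[Theorem 2.3]{B-FT}. Here $L$ is only required to have bounded degree.

\begin{thm}\label{t-gen}
Fix $d,r,\eps$ and $\delta>0$. Consider projective generalised pairs $(X,B+M)$, contractions $f\colon X\to Z$ and $\R$-divisors $\Delta$ such that
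\begin{itemize}
\item $(X,B+M)$ is generalised $\eps$-lc and $\dim X=d$,
\item the general fibres of $f$ are rationally connected,
\item $K_X+B+M\equiv f^*L$ with $L$ an $\R$-Cartier divisor,
\item $A^{\dim Z}\le r$ and $A^{\dim Z-1}\cdot L\le r$ for a very ample divisor $A$ on $Z$, and
\item $0\le \Delta\le B$, with non-zero coefficients at least $\delta$.
\end{itemize}
Then the $(X,\Delta)$ are log bounded.
\end{thm}

{\textbf{\sffamily{Decomposition of ample divisors.}}}
Our induction uses the following numerical notion.

\begin{defn}\label{d-adj}
An $\R$-Cartier divisor $D$ on a normal projective variety $X$ is \emph{$\eps$-adjoint} if its numerical class is a limit of classes $K_X+B$ with $(X,B)$ $\eps$-lc.
\end{defn}

\begin{thm}\label{t-dec}
Given $d,r,\eps$, there is a number $l$ with the following property. Assume that
\begin{itemize}
\item $f\colon X\to Z$ is a contraction of normal projective varieties with rationally connected general fibres, and $\dim X=d$,
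\item $A$ is very ample on $Z$ with $A^{\dim Z}\le r$, and $f^*A$ is $\eps$-adjoint, and
\item $H$ is an $\R$-Cartier divisor on $X$ which is ample over $Z$.
\end{itemize}
Then there are an $\R$-Cartier divisor $Q$ on $Z$, nef Cartier divisors $N_j$ on $X$ and real numbers $\mu_j>0$ such that
$$
H+f^*Q\equiv\sum\mu_jN_j\quad\text{and}\quad \Big(f^*A+\sum N_j\Big)^d\le l .
$$
\end{thm}

{\textbf{\sffamily{Uniform Zariski decompositions.}}}
The main ingredient of Theorem \ref{t-dec} does not involve rational connectedness. Positive parts are defined in \ref{ss-val}. Given divisors $D_1,\dots,D_k$ and $\beta\in\R^k$, we write $D(\beta)=\sum\beta_iD_i$.

\begin{thm}\label{t-zar}
Given $d,r,\eps$ and a polytope $\Pi\subset\R_{\ge0}^k$, there is a number $l$ with the following property. Assume that
\begin{itemize}
\item $X$ is a $\Q$-factorial projective variety of dimension $d$,
\item $A$ is very ample on $X$ with $A^d\le r$,
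\item $D_1,\dots,D_k$ are pseudo-effective Cartier divisors with $A^{d-1}\cdot D_i\le r$, and
\item $D(\beta)$ is $\eps$-adjoint for every $\beta\in\Pi$.
\end{itemize}
Then for each $\beta\in\Pi$, the divisor $D(\beta)$ has a positive part $\sum\mu_jN_j$ on some resolution $p\colon W\to X$, where $\mu_j>0$, the $N_j$ are nef Cartier divisors, and $(p^*A+\sum N_j)^d\le l$.
\end{thm}

\begin{exa}
Rational connectedness cannot be weakened to uniruledness in Theorem \ref{t-main}. Indeed, the products of $\PP^1$ with projective K3 surfaces have nef anti-canonical divisor and are unbounded.
\end{exa}

\begin{exa}
The proof in \cite{B-FT} constructs klt complements of bounded index. These need not exist in our setting. Let $X$ be a Halphen surface of index $m\ge2$, let $C\sim-K_X$ be its half-fibre, and let $G\sim mC$ be a general fibre. Then $(X,\frac1mG)$ is a $\frac12$-lc Calabi-Yau pair. But for $0<n<m$ the only member of $|-nK_X|$ is $nC$, so there is no klt $n$-complement.
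\end{exa}

{\textbf{\sffamily{Plan of the paper.}}}
Section 3 contains preliminaries. In Section 4 we construct the valuations mentioned above. Theorem \ref{t-zar} is proved in Section 5, and the remaining results in Section 6.

\section{\bf Preliminaries}

\subsection{Conventions}
We use the terminology of \cite[Section 3]{B-FT} for pairs, generalised pairs and bounded families. Our hypotheses and conclusions are unaffected by extensions of algebraically closed fields, so we work over $\C$. We always assume $0<\eps<1$. A quantity is \emph{fixed}, or \emph{bounded}, if it depends only on, or is bounded in terms of, the numerical data of the statement being proved. When a very ample divisor $A$ on a $d$-dimensional variety is given, we put $\deg G=A^{d-1}\cdot G$.

\begin{lem}\label{l-proj}
Let $A$ be very ample on a normal projective variety $X$ of dimension $d$.
\begin{enumerate}
\item If $G\ge0$, then $G\le G'$ for some $G'\sim_\R(\deg G)A$. In particular $\vol(G)\le(\deg G)^dA^d$.
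\item If $N$ is nef, then $(\deg N)A-N$ is nef.
\item If $\pi\colon X'\to X$ is a birational contraction with $X'$ normal, then $|K_{X'}+(d+1)\pi^*A|$ has a member containing all the exceptional divisors.
\end{enumerate}
\end{lem}
\begin{proof}
Take a finite linear projection $p\colon X\to\PP^d$. For (1) put $G'=p^*p_*G$. For (3) take the ramification divisor of $p\circ\pi$. In (2) we may assume by continuity and scaling that $N$ is very ample. Given $x\in X$, choose $G\in|N|$ disjoint from $p^{-1}(p(x))$. Then $p^*p_*G-G$ is a member of $|(\deg N)A-N|$ missing $x$.
\end{proof}

\subsection{Valuations, nef models and positive parts}\label{ss-val}
A \emph{valuation} will mean $v=c\ord_E$, where $E$ is a prime divisor on a birational model and $c\in\Q_{\ge0}$. It is \emph{integral} if $c\in\Z$. Its log discrepancy is $a(v,X,B)=c\,a(E,X,B)$.

For a big $\R$-Cartier divisor $P$ put $\sigma_v(P)=\inf\{v(G)\mid 0\le G\sim_\R P\}$. For pseudo-effective $P$ put $\sigma_v(P)=\lim_{\eta\to0^+}\sigma_v(P+\eta A)$, with $A$ ample. This function depends only on the numerical class. It is continuous on the big cone, is compatible with birational pullback, and does not increase when a nef divisor is added \cite[Chapter III]{Nakayama}. A nef divisor $N$ on a resolution $p\colon W\to X$ is a \emph{positive part} of $P$ if $p^*P\equiv N+E$, where $v(E)=\sigma_v(P)$ for every $v$. If it exists, it is unique up to pullback and numerical equivalence.

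Let $X\bir Y$ be a birational map of $\Q$-factorial projective varieties whose inverse contracts no divisor. Let $p\colon W\to X$ and $q\colon W\to Y$ be a common resolution, and let $P_Y$ denote the pushdown of $P$. By the negativity lemma, $p^*P-q^*P_Y$ depends only on the numerical class of $P$, and it is $\le0$ when $P$ is nef. The map is \emph{$P$-non-positive} if $p^*P\ge q^*P_Y$. It is then also $(P-N)$-non-positive for every nef $N$. If moreover $P$ is pseudo-effective, then
$$
\sigma_v(P)=\sigma_v(P_Y)+v(p^*P-q^*P_Y),
$$
so $P$ and $P_Y$ have the same positive parts. We call $Y$ a \emph{nef model} of $P$ if the map is $P$-non-positive and $P_Y$ is nef.

\subsection{Multiplier ideals}\label{ss-mult}
We use two standard facts \cite[Chapter 9]{Laz}. Let $(S,\Theta)$ be a projective pair and let $A$ be ample and base point free. If $lA-(K_S+\Theta)$ is ample, then $\mathcal J(S,\Theta)\otimes\mathcal O_S((l+\dim S)A)$ is globally generated. Secondly, for $G\ge0$ on a smooth variety $W$,
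\begin{equation}\label{e-mult}
v(G)-a(v,W,0)\le v(\mathcal J(G))\le v(G).
\end{equation}
The second inequality follows from subadditivity, which gives $\mathcal O_W(-\lceil mG\rceil)\subseteq\mathcal J(mG)\subseteq\mathcal J(G)^m$ for all $m$.

\subsection{Known boundedness results}\label{ss-known}
We use the MMP of \cite{BCHM} freely, as well as the following theorems.
\begin{enumerate}
\item For a $(d,r,\eps)$-Fano type fibration there is a very ample $A_X$ on $X$ with $A_X^d$ bounded and $A_X-f^*A$ nef. This is \cite[Theorem 1.3]{B-FT}, applied after adding half of a general member of $|f^*A|$ to the boundary, together with Lemma \ref{l-proj}(2).
\item Let $(X,B)$ be projective $\eps$-lc of dimension $d$, and let $A$ be very ample with $A^d\le r$ and $A-B$ pseudo-effective. There is $t=t(d,r,\eps)>0$ such that $(X,B+tG)$ is lc for all $0\le G\sim_\R A$ \cite[Theorem 1.8]{B-BAB}.
\item Let $(X,B)$ be $\eps$-lc of dimension $d$ with $B$ rational, and let $X\to T$ be a contraction with $K_X+B\sim_\Q0/T$ and $-K_X$ big over $T$. Then the generalised pair on $T$ given by the canonical bundle formula is generalised $\delta$-lc, where $\delta=\delta(d,\eps)>0$ \cite[Theorem 1.1]{B-sing}.
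\item Let $(X,B)$ be projective klt of dimension $d$, and let $N$ be a nef and big Cartier divisor with $N-(K_X+B)$ nef and big. There is $m=m(d)$ such that $mN$ is the pullback of a very ample divisor under a birational contraction \cite[Theorem 1.1 and Lemma 1.2]{Kollar-ebpf}.
\end{enumerate}

\subsection{Adjoint divisors}\label{ss-adj}
The $\eps$-adjoint classes form a closed convex set which is stable under adding nef classes. If $D$ is $\eps$-adjoint and $H$ is ample, then $D+H\equiv K_X+B$ with $(X,B)$ $\eps$-lc and $B$ big.

Call a curve \emph{minimal} if it has the least degree among the curves spanning a given extremal ray. Applying the cone theorem to $D+H$ and letting $H$ tend to zero, we see that every $D$-negative extremal ray can be contracted, and that its minimal curves satisfy
\begin{equation}\label{e-length}
D\cdot C\ge-2\dim X.
\end{equation}

If $(X,B+M)$ is projective and generalised $\eps$-lc, then $K_X+B+M$ is $\frac\eps2$-adjoint. Indeed, take a log resolution $\phi\colon X'\to X$ carrying the nef part $M'$ and an exceptional divisor $E\ge0$ with $-E$ ample over $X$. For $H$ ample and $\eta>0$ small, $M'+\phi^*H-\eta E$ is ample. Add $\eta E$ and a general effective representative of this ample class to the crepant sub-boundary on $X'$, and push down.

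\begin{lem}\label{l-deg}
Given $d,r,\eps$, there are $t\in(0,1)$ and $c\in\Z_{>0}$ as follows. Let $A$ be very ample on a normal projective variety $X$ of dimension $d$, with $A^d\le r$.
\begin{enumerate}
\item If $(X,B)$ is $\eps$-lc, $G\ge0$ is $\R$-Cartier, and $K_X+B$ and $G$ have degree at most $r$, then $t\,v(G)\le\frac12a(v,X,B)$ for all $v$.
\item If $D$ is $\eps$-adjoint, $P$ is $\R$-Cartier and pseudo-effective, and both have degree at most $r$, then $D+tP$ is $\frac\eps2$-adjoint, and $cA\pm D$ and $cA\pm P$ are ample. If $P$ is Cartier, then $cA+P$ is very ample.
\end{enumerate}
\end{lem}
\begin{proof}
By Lemma \ref{l-proj}(3), $\deg B\le(d+2)r$. So (1) follows from Lemma \ref{l-proj}(1) and \ref{ss-known}(2), applied to a fixed multiple of $A$. Applying (1), with $2r$ in place of $r$, to approximations of $D$ and $P$ gives the first claim of (2). By \eqref{e-length}, $D+2dA$ and $D+tP+2dA$ are nef, so Lemma \ref{l-proj}(2) gives the ampleness claims. After increasing $c$, the last claim follows from Kawamata-Viehweg vanishing and Castelnuovo-Mumford regularity.
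\end{proof}

\begin{lem}\label{l-push}
If $D$ is $\eps$-adjoint and $X\bir Y$ is $D$-non-positive, then $D_Y$ is $\frac\eps2$-adjoint. More precisely, let $A$ be ample and $\eta>0$ small. If $(X,B)$ is $\eps$-lc with $K_X+B\equiv D+\eta A$, then $(Y,B_Y)$ is $\frac\eps2$-lc.
\end{lem}
\begin{proof}
With notation as in \ref{ss-val}, choose $G\ge0$ with $q^*A_Y-p^*A\le p^*G$. Then $a(v,Y,B_Y)\ge a(v,X,B)-\eta\,v(G)$ for all $v$. Apply Lemma \ref{l-deg}(1) to the single variety $X$.
\end{proof}

\begin{lem}\label{l-FT}
Let $g\colon X\to T$ be a contraction of normal projective varieties, with $\dim X=d$ and $-K_X$ big over $T$. Let $L$ be a Cartier divisor on $T$ with $g^*L$ $\eps$-adjoint. Then
\begin{enumerate}
\item $X$ is of Fano type over $T$, and $L$ is $\delta$-adjoint for some $\delta=\delta(d,\eps)>0$;
\item if $L$ is very ample with $L^{\dim T}\le r$, then $X$ has a very ample divisor $A_X$ with $A_X-g^*L$ nef and $A_X^d$ bounded in terms of $d,r,\eps$.
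\end{enumerate}
\end{lem}
\begin{proof}
Write $g^*G-K_X\sim_\Q H_1+E$, with $G$ and $H_1$ ample and $E\ge0$. Choose a Cartier divisor $E'\ge E$. For small $s>0$, take an $\eps$-lc pair with $K_X+B_0\equiv g^*L+\frac s2H_1$, and put $B_1=(1-s)B_0+sE$. Since $B_1\le B_0+sE'$, Lemma \ref{l-deg}(1) applied to $X$ shows that $(X,B_1)$ is $\frac\eps2$-lc. Also
$$
K_X+B_1\equiv g^*((1-s)L+sG)-\tfrac12s(1+s)H_1 .
$$
Hence for any given ample $\Q$-divisor $H$ on $T$, the divisor $g^*(L+H)-(K_X+B_1)$ is ample when $s$ is small. In particular $X$ is of Fano type over $T$. Perturb $B_1$ to make it rational and add a general ample $\Q$-divisor. We get an $\frac\eps3$-lc pair with $K_X+B\sim_\Q g^*(L+H)$.

Now (1) follows from \ref{ss-known}(3) and \ref{ss-adj} by letting $H$ tend to zero; when $g$ is birational, simply push $B$ down. For (2), take $H=\frac12L$ and apply \ref{ss-known}(1) with $A=2L$.
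\end{proof}

\section{\bf Valuations with prescribed fractional parts}

This section proves the following local statement.

\begin{thm}\label{t-torus}
Let $(U,\Delta)$ be an affine klt pair of dimension $n$ on which $\Gm$ acts with a fixed point, and let $\theta\in\Q$. Then there is a valuation $w$ with centre on $U$ such that
\begin{itemize}
\item $a(w,U,\Delta)\le2n+2$, and
\item $w(h)\in m\theta+\Z$ for every rational function $h\ne0$ of weight $m$.
\end{itemize}
\end{thm}

We will degenerate curves in the smooth locus of $U$ to a curve with many branches, and compare the dimensions of the two deformation spaces. The finite dimensional model for these spaces is adapted from Drinfeld \cite{Drinfeld}.

\subsection{Reductions and notation}
Dividing by the kernel of the action and changing $\theta$ accordingly, we may assume the action is faithful. If the action is trivial, or if $\theta\in\Z$, the trivial valuation works. So let $\theta=j_0/N$ in lowest terms, with $N\ge2$.

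Take an equivariant $\Q$-factorial terminal model of $(U,\Delta)$. Its crepant boundary is effective, and it has a fixed point by Borel's theorem. By Sumihiro's theorem this point has an invariant affine neighbourhood. Thus we may assume that $\Delta=0$ and that $U=\Spec R$ is terminal. Shrinking $U$ further, a multiple of $K_U$ is trivialised by a semi-invariant section.

Grade $R$ by $\Z/N$, giving a function of weight $m$ the degree $j_0m$, and denote the pieces by $R_{[j]}$. Call a valuation $w$ with centre on $U$ \emph{twisted} if $w(h)\in\frac jN+\Z$ for all $j$ and all $0\ne h\in R_{[j]}$. Let $\kappa$ be the infimum of $a(w,U,0)$ over the twisted valuations. It is enough to prove
\begin{equation}\label{e-kappa}
\kappa\le2n+1+\tfrac1N .
\end{equation}

Choose a Noether normalisation $x=(x_1,\dots,x_n)$ of $R_{[0]}$. Since $R_{[1]}$ generates the field $\C(U)$, a general $y\in R_{[1]}$ satisfies $\C(U)=\C(x,y)$. The monic minimal polynomial $\Phi(X,Y)$ of $y$ lies in $\C[X,Y^N]$. Write $\Phi_Y$ for its derivative in $Y$, and $dx=dx_1\wedge\dots\wedge dx_n$. There are $\ell\in\Z_{>0}$ and $\rho_1,\rho_2\in\C[X,Y^N]$ such that, on $U$,
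\begin{equation}\label{e-rho}
\ell\Div(dx/\Phi_Y)=\Div(\rho_1/\rho_2).
\end{equation}
Put $\delta=Y\Phi_Y\rho_1\rho_2\in\C[X,Y^N]$.

\subsection{Codimensions of sets of arcs}
For $\iota\in\{0,1\}$, let $\mathcal L_\iota=\C[[s]]^n\times s^{\iota/N}\C[[s]]$. Orders are normalised by $\ord s=1$. For an integer $e\ge1$ and $b\in\Q$, let $\mathcal L_\iota(e,b)$ be the set of $(x,y)\in\mathcal L_\iota$ with
$$
\ord\delta=e,\qquad\ord\rho_1-\ord\rho_2=\ell b,\qquad\ord\Phi\ge3e.
$$
This is a constructible condition on finitely many coefficients, so it has a codimension.

\begin{lem}\label{l-arcs}
The codimension of $\mathcal L_0(e,b)$ is at least $3e+b+1$. The codimension of $\mathcal L_1(e,b)$ is at least $3e+b+\kappa-\frac1N$.
\end{lem}
\begin{proof}
Where $\delta\ne0$, the variety $\Spec R_{[0]}$ coincides with the hypersurface $\Phi=0$ in the coordinates $(x,y^N)$, and it is \'etale over $\A^n$. Take a resolution $W\to\Spec R_{[0]}$ which is an isomorphism over this open set, and such that the zero set of $\delta$ is a simple normal crossing divisor $\sum E_i$.

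Let $(x,y)\in\mathcal L_\iota(e,b)$ and put $e'=\ord\Phi_Y\le e$. By Hensel's lemma, $\Phi(x,Y)$ has a root $y'\in s^{\iota/N}\C[[s]]$ with $\ord(y-y')\ge3e-e'\ge 2e$. Each factor of $\delta$ has the same order at $(x,y')$ as at $(x,y)$. The arc $(x,y'^N)$ lifts to $W$, with some orders $\nu_i$ along the $E_i$. Since $\ord\delta=e$, only finitely many vectors $\nu$ occur, and all are non-zero.

Fix an irreducible component of the set of arcs on $W$ with orders $\nu$. It has codimension $\sum\nu_i$, and it defines an integral monomial valuation $v$. Let $w$ be an extension of $v$ to $\C(U)$. By the change of variables formula (see \cite[Lemma 3.4]{DL} and its proof), the image of this component in $\C[[s]]^n$ has codimension at least
$$
\sum\nu_i(1+\ord_{E_i}dx)=a(w,U,0)+w(\Div_Udx)=a(w,U,0)+b+e'.
$$
The first equality is the ramification formula for log discrepancies, and the second is \eqref{e-rho}. Given $x$, there are finitely many roots $y'$. The condition $\ord(y-y')\ge3e-e'$ has codimension $3e-e'-\frac\iota N$. So the corresponding part of $\mathcal L_\iota(e,b)$ has codimension at least $3e+b+a(w,U,0)-\frac\iota N$.

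Finally, $v(y^N)\equiv\iota\pmod N$. If $\iota=0$, then $w$ is integral and non-trivial, so $a(w,U,0)\ge1$ because $U$ is terminal. If $\iota=1$, then $w$ is twisted, so $a(w,U,0)\ge\kappa$.
\end{proof}

\subsection{A formal surface meeting the singular locus in at most one point}
For an ample line bundle $M$ on a curve $\Gamma$, put $S_j=H^0(M^j)$, $S=\bigoplus_{j\ge0}S_j$ and $\widehat S=\prod_{j\ge0}S_j$.

\begin{lem}\label{l-surface}
There are a smooth projective curve $\Gamma$ of some genus $g$, a line bundle $M$ of degree $>2g$, and a $\C$-algebra homomorphism $\phi\colon R\to\widehat S$ such that
\begin{itemize}
\item $\phi$ respects degrees modulo $N$, and $\phi(\delta(x,y))\ne0$, and
\item every non-closed point of $\Spec\widehat S$ maps to the smooth locus of $U$.
\end{itemize}
\end{lem}
\begin{proof}
\emph{Step 1. We degenerate $U$ to a cone.}
There is a $\Gm$-invariant Koll\'ar component $E$ over the fixed point. The extended Rees algebra of $\ord_E$ is finitely generated, and the spectrum $C$ of its associated graded ring is klt \cite[Sections 2.4 and 4]{LX}. For $q\in\Z_{>0}$, let
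$$
\mathcal R=\bigoplus_{i\in\Z}\{h\in R\mid q\ord_E(h)\ge i\}\,t^{-i}.
$$
This ring is flat over $\C[t]$, with $\mathcal R/(t-1)=R$ and $\mathcal R/(t)=\mathcal O(C)$. Grade it by giving $ht^{-i}$ the degree $Ni+j_0m$ when $h$ has weight $m$. Thus $t$ has degree $-N$. Since $\mathcal O(C)$ is finitely generated, for $q\gg0$ it is generated over $\C$ by elements of positive degree. Choose a homogeneous $\tilde\delta\in\mathcal R\setminus t\mathcal R$ which maps to $\delta(x,y)\in R$.

\medskip
\emph{Step 2. We choose the curve.}
Let $\overline C=\Proj\mathcal O(C)[z_1,z_2]$, where $\deg z_i=1$. The cone $C\times\A^2$ is klt and its $\Gm$-action is free in codimension one. So $\overline C$ is a klt Fano variety \cite[Proposition 42]{Kollar-Seifert}. The open subset $\overline C^\circ=(C_{\rm sm}\times(\A^2\setminus0))/\Gm$ is smooth, and its complement has codimension at least two.

By \cite[Theorem 1.3 and Proposition 2.7]{JLR}, there is a single smooth projective curve $\Gamma$ with maps to $\overline C^\circ$, through a general point, for which the pullback of the tangent bundle has arbitrarily large minimal slope. Let $M$ be the pullback of $\mathcal O(1)$. We can then assume that $\deg M>2g$ and that the pullback of the tangent bundle is nef.

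Let $T=\Spec S$ and let $T^\circ$ be the complement of the vertex. We obtain an equivariant map $\phi_0\colon T^\circ\to C_{\rm sm}$, and we can assume $\phi_0^*\tilde\delta\ne0$. The bundle $\phi_0^*T_C$ descends to a bundle $\mathcal E$ on $\Gamma$. By the Euler sequence, $\mathcal E\oplus M^{\oplus2}$ is an extension of the pullback of $T_{\overline C}$ by $\mathcal O_\Gamma$. Hence $\mathcal E$ is nef, and $H^1(\mathcal E\otimes M^j)=0$ for all $j\ge1$.

\medskip
\emph{Step 3. We lift $\phi_0$ to $U$.}
The morphism $\Spec\mathcal R\to\A^1$ is smooth along $C_{\rm sm}$. So an equivariant lift of $\phi_0$ to $T^\circ\times\Spec\C[t]/(t^i)$ extends modulo $t^{i+1}$ locally over $\Gamma$. The local extensions form a torsor under $\mathcal E\otimes M^{Ni}$, hence a global extension exists. In the limit, an element of $\mathcal R$ of degree $j$ is sent to a series $\sum_{i\ge0}b_it^i$ with $b_i\in S_{j+Ni}$. Setting $t=1$ defines $\phi$. The first property is clear from the construction.

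The non-smooth locus of $\Spec\mathcal R\to\A^1$ is cut out by homogeneous elements. The terms $b_0$ of their images have no common zero on $T^\circ$, so these images generate an ideal of finite colength in $\widehat S$. This gives the second property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-torus}]
\emph{Step 1. We construct a family of curves.}
Put $\hat\delta=\phi(\delta(x,y))$. Choose $\tau\in S_N$ with $k=N\deg M$ simple zeros on $\Gamma$, none of which is a zero of the lowest degree term of $\hat\delta$. Let $\overline T=\Spec\bigoplus_iS_{Ni}$. The map $T\to\overline T$ is \'etale away from the vertex. The morphism $\tau\colon\overline T\to\A^1$ is flat with reduced fibres, and is smooth away from the vertex. The normalisation of its fibre over $0$ consists of $k$ affine lines. On each line there is a coordinate $s$ such that the elements of $S_{Ni+\iota}$ restrict to multiples of $s^{i+\iota/N}$.

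For a large integer $m$, consider the vector space
$$
V=\Big(\bigoplus_{i=0}^mS_{Ni}\Big)^{n}\oplus\bigoplus_{i=0}^mS_{Ni+1},
$$
whose elements we denote by $(x,y)$. Restriction to the $k$ lines is a linear map
\begin{equation}\label{e-res}
V\to\big(\C[s]_{\le m}^n\times s^{1/N}\C[s]_{\le m}\big)^k .
\end{equation}
The evaluation map $S_j\to\C^k$ at the zeros of $\tau$ is surjective for $j>N$, because $H^1(M^{j-N})=0$. So only the degrees $0,1,N$ contribute to the cokernel of \eqref{e-res}. This cokernel therefore has dimension at most $(2n+1)k$.

\medskip
\emph{Step 2. We define a finite dimensional deformation space.}
The ring $\widehat S/(\hat\delta^3)$ is finite over $\C[[\tau]]$. So for $m\gg0$ there is $(x',y')\in V\otimes\C[[\tau]]$ congruent to $(\phi(x),\phi(y))$ modulo $\hat\delta^3$. Then $\delta(x',y')$ is $\hat\delta$ times a unit, and $\hat\delta^3$ divides $\Phi(x',y')$. View $(x',y')$ as a section $\xi\colon\Spec\C[[\tau]]\to\A^1\times V$, with closed point $\xi_0$.

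Consider the family of curves $\overline T\times V\to\A^1\times V$, and in it the zero scheme of $\delta(x,y)$. The vertex is an isolated point of this scheme over $\xi_0$. Hence, over a connected \'etale neighbourhood $\mathcal V$ of $\xi_0$, the zero scheme splits as $\mathcal Z\sqcup\mathcal Z'$, where $\mathcal Z$ is finite over $\mathcal V$ and its fibre over $\xi_0$ is supported at the vertex. Since $y$ vanishes at the vertex, we can shrink $\mathcal V$ so that the vertex belongs to $\mathcal Z$ wherever $\tau=0$.

The scheme $\mathcal Z$ is a relative Cartier divisor. Its degree $e$ is determined by $\tau$ and $\hat\delta$, so it does not depend on $m$. The factors $\rho_1,\rho_2$ of $\delta$ also define relative Cartier divisors near $\mathcal Z$, and these have constant degrees. Write the difference of their degrees as $\ell b$.

Let $\mathcal H\subseteq\mathcal V$ be the closed subscheme over which $\Phi(x,y)$ vanishes on $3\mathcal Z$, and let $\mathcal H_0$ be its fibre over $\tau=0$. The section $\xi$ lifts to $\mathcal H$.

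\medskip
\emph{Step 3. We bound $\dim\mathcal H_0$ from above.}
At a point of $\mathcal H_0$, the support of $\mathcal Z$ consists of the vertex and $h\le e$ other points. The expansions of $(x,y)$ on the $k$ branches at the vertex lie in sets $\mathcal L_1(e_i,b_i)$. Its expansions at the other points, computed on $T$, lie in sets $\mathcal L_0(e_i,b_i)$. Here $\sum e_i=e$ and $\sum b_i=b$, and the $(e_i,b_i)$ belong to a finite set independent of $m$.

For $m\gg0$, polynomials of degree at most $m$ realise independently all the jets involved. So once the $h$ points are given, Lemma \ref{l-arcs} and \eqref{e-res} show that these conditions have codimension at least
$$
3e+b+h+k(\kappa-\tfrac1N)-(2n+1)k
$$
in $V$. Letting the $h$ points move, we obtain
\begin{equation}\label{e-upper}
\dim\mathcal H_0\le\dim V-3e-b-k(\kappa-\tfrac1N)+(2n+1)k .
\end{equation}

\emph{Step 4. We bound $\dim\mathcal H_0$ from below.}
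Let $\K$ be an algebraic closure of $\C((\tau))$. The section $\xi$ gives a point $\xi_\K$ of the fibre $\mathcal H_\K$. We claim that
\begin{equation}\label{e-lower}
\dim_{\xi_\K}\mathcal H_\K\ge\dim V-3e-b .
\end{equation}
By semicontinuity of fibre dimension, the same bound then holds for $\dim\mathcal H_0$. Together with \eqref{e-upper}, this proves \eqref{e-kappa}.

Take a point of $\mathcal Z$ over $\xi_\K$, with local contributions $e_i,b_i$ to $e,b$. Lift it to the corresponding fibre of $T$, and identify the completed local ring there with $\K[[s]]$. The compatible maps from the rings $\widehat S/(\hat\delta^j)$ give a homomorphism $\widehat S\to\K[[s]]$ under which $\tau$ becomes a unit. By Lemma \ref{l-surface}, its composite with $\phi$ is an arc $\gamma$ in the smooth locus of $U_\K$. In $\K[[s]]^{n+1}$ we have $(x',y')=(x(\gamma),y(\gamma))+\delta(\gamma)^3c$ for some vector $c$.

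Let $\Lambda$ be a local Artin $\K$-algebra with residue field $\K$ and maximal ideal $\mathfrak m$. For a deformation $\tilde\gamma$ of $\gamma$ over $\Lambda$ and $u\in\mathfrak m[[s]]$, put
$$
\Psi(\tilde\gamma,u)=(x(\tilde\gamma),y(\tilde\gamma))+\delta(\tilde\gamma)^3c+\big(0,\,u\,(\delta^3/\Phi_Y)(\tilde\gamma)\big).
$$
By Taylor expansion, at $\Psi(\tilde\gamma,u)$ the function $\delta$ is a unit times $\delta(\tilde\gamma)$, and $\delta^3$ divides $\Phi$.

In local coordinates on $U_\K$, the linear part of $\Psi$ is a square matrix over $\K[[s]]$. Put $e'=\ord\Phi_Y(\gamma)$. By \eqref{e-rho}, the Jacobian determinant of $x$ has order $b_i+e'\le e_i$ along $\gamma$. The term $\delta^3c$ changes this determinant only in order $\ge2e_i$. So the determinant of the linear part of $\Psi$ has order
$$
(b_i+e')+(3e_i-e')=3e_i+b_i.
$$
Choose a complement $Q_i$ to the image of the linear part; it is a $\K$-vector space of this dimension. By induction on the length of $\Lambda$, every deformation of $(x',y')$ in $\Lambda[[s]]^{n+1}$ is uniquely of the form $\Psi(\tilde\gamma,u)+z$ with $z\in Q_i\otimes\mathfrak m$.

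The element $z$ is functorial in $\Lambda$. Thus the condition $z=0$ amounts to $3e_i+b_i$ equations in the completed local ring of $V_\K$ at $\xi_\K$. Summing over the points of $\mathcal Z$, we get $3e+b$ equations whose zero scheme is contained in $\mathcal H_\K$. Now \eqref{e-lower} follows from Krull's height theorem.
\end{proof}

\section{\bf Boundedness of nef models}

In this section we prove Theorem \ref{t-zar}.

\subsection{Set-up}\label{ss-setup}
Fix $d,r,\eps$ and a vector $\alpha\in\R_{>0}^k$ whose entries are linearly independent over $\Q$. We consider the following data:
\begin{itemize}
\item a $\Q$-factorial projective variety $X$ of dimension $d$, with a very ample divisor $A$ such that $A^d\le r$, and
\item pseudo-effective Cartier divisors $D_1,\dots,D_k$ of degree at most $r$, such that $D:=D(\alpha)$ is $\eps$-adjoint.
\end{itemize}
For $\lambda>0$, put $P_\lambda=D+\lambda A$. This divisor is big, and by \ref{ss-adj} and \cite{BCHM} it has a nef model on which it is semi-ample. It is convenient to put $D_0=A$, and to write $D[m]=\sum_{i=0}^km_iD_i$ for $m\in\R^{k+1}$.

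\subsection{Nef models for a fixed scaling number}
The first step of the next proof is an argument of Han, Qi and Zhuang \cite[Lemma 3.19]{HQZ}.

\begin{lem}\label{l-big}
Fix also $\lambda>0$, and let $Y$ be a nef model of $P_\lambda$. Then there is a fixed $I\in\Z_{>0}$ such that $IG$ is Cartier for every integral divisor $G$ on $Y$. Moreover, $Y$ has a very ample divisor $A'$ with $A'^d$ and $A'^{d-1}\cdot A_Y$ bounded.
\end{lem}
\begin{proof}
\emph{Step 1. We bound the Cartier indices.}
Put $P=P_\lambda\equiv K_X+B$, with $(X,B)$ $\eps$-lc. Each $0\le G_Y\sim_\R P_Y$ is the pushdown of some $0\le G\sim_\R P$, and $v(G_Y)\le v(G)$ for all $v$. So by Lemma \ref{l-deg}(1), there is a fixed $t\in(0,1)$ with
\begin{equation}\label{e-lct}
t\,v(G_Y)\le\tfrac12a(v,X,B)\le\tfrac12a(v,Y,B_Y).
\end{equation}
Let $v$ be centred at a closed point. Counting sections, for every $s$ with $s^d\vol(v)<\vol(P_Y)$ we can find $G_Y$ with $v(G_Y)\ge s$. Since $\vol(P_Y)=\vol(P)\ge\lambda^d$, we get $a(v,Y,0)^d\vol(v)\ge(2t\lambda)^d$. Thus the local volumes of $Y$ are at least $(2t\lambda)^d$. The Cartier index of a $\Q$-Cartier integral divisor at a klt point is at most $d^d$ divided by the local volume \cite[Corollary 1.4]{XZ}. This gives $I$.

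\medskip
\emph{Step 2. We approximate a multiple of $P_Y$ by an integral nef divisor.}
By Lemma \ref{l-deg}(2), there is a fixed $\eta_0>0$ such that $\frac t2P\pm D[z]$ are big whenever $|z|\le\eta_0$. By \eqref{e-lct}, for such $z$ we have
$$
L_z:=(1+\tfrac t2)P_Y+D[z]_Y\equiv K_Y+B_z
$$
with $(Y,B_z)$ $\frac\eps2$-lc. Fix $0<\eta<\frac1{2dI}$. By Dirichlet's approximation theorem, there are a bounded integer $q\ge2$, a vector $m\in\Z^{k+1}$ and $|z|\le\eta_0$ such that
$$
N:=D[m]_Y=qP_Y+\eta D[z]_Y .
$$
The divisor $N-\eta L_z$ is nef. If $N$ were negative on an extremal ray, then \eqref{e-length} applied to $L_z$ would give a curve with $-2d\eta\le N\cdot C<0$. This is impossible because $IN$ is Cartier. So $N$ is nef.

\medskip
\emph{Step 3. We bound $Y$.}
The divisors $N-P_Y$ and $(q+1)P_Y-N$ are big, so $N$ is big of bounded volume. Also $N-(K_Y+\eta B_z+(1-\eta)B_Y)$ is nef. In particular, $N$ is $\frac\eps2$-adjoint. By \ref{ss-known}(4), a fixed multiple of $N$ is the pullback of a very ample divisor under a birational contraction. Lemma \ref{l-FT}(2) now gives a very ample $A'$ of bounded degree with $A'-N$ nef. Then $A'-\lambda A_Y$ is pseudo-effective, which bounds $A'^{d-1}\cdot A_Y$.
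\end{proof}

In this lemma, the map $X\bir Y$ is $D$-non-positive, so $D_Y$ is $\frac\eps2$-adjoint by Lemma \ref{l-push}. The $D_{i,Y}$ have bounded degree because the $cA_Y-D_{i,Y}$ are pseudo-effective for a fixed $c$. Hence $Y$, $A'$ and the $ID_{i,Y}$ again satisfy \ref{ss-setup}, with new fixed numerical data.

\subsection{A gap for nef thresholds}
We start with a standard consequence of the bound on lengths of extremal rays.

\begin{lem}\label{l-rays}
In the set-up \ref{ss-setup}:
\begin{enumerate}
\item there is a fixed $\gamma>0$ such that $D\cdot C\le-\gamma$ for every curve $C$ spanning a $D$-negative extremal ray;
\item there is a fixed expression $\alpha=\sum\mu_jm_j$, with $\mu_j>0$ and $m_j\in\Z_{\ge0}^k$, such that the $D(m_j)$ are nef whenever $D$ is nef.
\end{enumerate}
\end{lem}
\begin{proof}
Fix $t>0$ such that the $D+2tD_i$ are $\frac\eps2$-adjoint. Consider an extremal ray on which $D$ or some $D+tD_j$ is negative, and let $C$ be a minimal curve in it. By \eqref{e-length}, $(D+2tD_i)\cdot C\ge-2d$ for all $i$. It follows first that $D\cdot C\le2d$, and then that $D_i\cdot C\ge-2d/t$ for all $i$. Since the $\alpha_i$ are positive, the integral vector $u=(D_i\cdot C)_i$ lies in a fixed finite set. This proves (1).

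If $D$ is nef, then $\alpha\cdot u>0$, because $u\ne0$ and the $\alpha_i$ are linearly independent over $\Q$. So the $D+t'D_i$ are nef for a fixed $t'\in(0,t)$. The corresponding $k$ vectors span a cone containing $\alpha$ in its interior, and we can choose the $m_j$ in this cone.
\end{proof}

The next proof uses two facts about a projective pair $(S,\Theta)$ with arbitrary singularities.
\begin{enumerate}
\item[(a)] Let $S\to V$ be a projective morphism which contracts no curve of the non-lc locus. If $K_S+\Theta$ is not nef over $V$, then some contracted curve $C$ satisfies $-2\dim S\le(K_S+\Theta)\cdot C<0$ \cite[Theorem 1.1]{Fujino}.
\item[(b)] Let $S'$ be the normalisation of an lc centre of $(S,\Theta)$, and let $H$ be an ample $\R$-divisor on $S'$. There is a pair $(S',\Theta')$ with $K_{S'}+\Theta'\equiv(K_S+\Theta)|_{S'}+H$, whose non-klt locus maps into the union of the non-lc locus and the strictly smaller lc centres. This follows from \cite[Theorem 1.1]{FH}, by absorbing the moduli part into $H$ as in \ref{ss-adj}.
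\end{enumerate}

\begin{prop}\label{p-gap}
In the set-up \ref{ss-setup}, there is a fixed $\lambda>0$ such that $D$ is nef whenever $P_\lambda$ is nef.
\end{prop}
\begin{proof}
\emph{Step 1. We treat subvarieties of bounded degree.}
We claim that for each fixed $l$ there is a fixed $\lambda>0$ with the following property: if $P_\lambda$ is nef, then $D$ is pseudo-effective on every subvariety of degree at most $l$.

Otherwise there is a sequence of counterexamples $S_n\subseteq X_n$ with $\lambda_n\to0$. The very ample divisors $A$ and $cA+D_i$ of Lemma \ref{l-deg} embed the $S_n$, with bounded degree, in a fixed product of projective spaces. After passing to a subsequence, the $S_n$ are fibres of one flat family over an irreducible base. On this family, $P_\lambda$ is represented by a fixed real combination of the tautological line bundles. For each $\lambda>0$ it is ample on some $S_n$, hence on the generic fibre. By semicontinuity of $h^0$, it is then big on every $S_n$. So $D|_{S_n}$ is pseudo-effective, a contradiction.

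\medskip
\emph{Step 2. We set up a descending induction.}
Suppose that $P_\lambda$ is nef but $D$ is not. Let $X\to V$ be the contraction of a $D$-negative extremal ray. By Lemma \ref{l-rays}(1), there is $\eta\in(0,1)$, depending on $X$ and the ray, such that $P_\eta\cdot C\le-\gamma/2$ for every contracted curve $C$.

Consider finite morphisms $S\to X$ from normal varieties, together with pairs $(S,\Delta)$ and numbers $b\ge1$, such that
\begin{itemize}
\item $K_S+\Delta\equiv bP_\eta|_S$, and
\item $S$ contains a curve contracted over $V$, but the non-klt locus of $(S,\Delta)$ does not.
\end{itemize}
Such data exist with $S=X$ and $b=1$. We will show the following. If $b$ and $(A|_S)^{\dim S}$ are bounded and $D|_S$ is pseudo-effective, then there are such data of smaller dimension, with bounds that do not involve $\lambda$ or $\eta$.

This is enough. Indeed, choose $\lambda$ in Step 1 for the largest degree bound occurring in $d$ repetitions. Then the construction can be repeated $d$ times, which is absurd since $S$ always contains a curve.

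\medskip
\emph{Step 3. We pass to an lc centre.}
Choose an $\R$-Cartier divisor $0\le G\equiv P_{\eta/2}|_S$. For $s=4d/\gamma$, every contracted curve satisfies $(K_S+\Delta+sG)\cdot C<-2d$. By (a), the non-klt locus of $(S,\Delta+sG)$ then contains a contracted curve. Let $s\in(0,4d/\gamma]$ be the least number with the latter property.

The non-lc locus of $(S,\Delta+sG)$ contains no contracted curve. Let $S_1$ be minimal among the lc centres which contain one, and let $S'$ be its normalisation. Apply (b) with $H=\frac{s\eta}2A|_{S'}$. We get data on $S'$ as in Step 2, with $b+s$ in place of $b$.

It remains to bound the degree of $S_1$. Let $G_1$ be a general sufficiently ample divisor containing $S_1$. For $0<\eta_1\ll\eta_2\ll1$, the non-klt locus of
$$
(S,\Delta+(s-\eta_1)G+\eta_2G_1)
$$
is the union of $S_1$ and a set containing no contracted curve. So $S_1$ is one of its irreducible components. By \ref{ss-mult} and Lemma \ref{l-deg}(2), this locus is cut out by sections of $l'A|_S$ for a bounded $l'$. B\'ezout's theorem now bounds the degree of $S_1$.
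\end{proof}

\subsection{Valuations attached to a wall}
Call $\lambda\in(0,1]$ a \emph{wall} if $P_\lambda$ has a nef model $Y$ on which $P_{\mu,Y}$ is not nef for any $0\le\mu<\lambda$.

\begin{prop}\label{p-cover}
Let $\lambda$ be a wall, and write $P_\lambda\equiv K_X+B$ with $(X,B)$ klt. There is $u\in\Z^{k+1}$ with $(u_1,\dots,u_k)\ne0$ such that, for every $\theta\in\Q$, there are an integral valuation $v$ and a vector $c\in\theta u+\Z^{k+1}$ satisfying
\begin{itemize}
\item $a(v,X,B)\le2(d+k+2)$,
\item $c\cdot m\le\sigma_v(D[m])$ for all $m\in\R^{k+1}$ with $D[m]$ pseudo-effective, and
\item equality holds for $m=(\lambda,\alpha)$.
\end{itemize}
\end{prop}
\begin{proof}
\emph{Step 1. We find a contraction.}
Let $Y$ be as in the definition of a wall. The map $X\bir Y$ is $P_{\lambda/2}$-non-positive. So $P_{\lambda/2,Y}$ is numerically the log canonical divisor of a klt pair with big boundary, and it is negative on only finitely many extremal rays. One of these rays is $P_{\lambda,Y}$-trivial. Let $\pi\colon Y\to V$ be its contraction and $C$ a contracted curve. Then $A_Y\cdot C>0$ and $D_Y\cdot C<0$. Since $P_\lambda$ is big, $\pi$ is birational. We have $K_Y+B_Y=\pi^*(K_V+B_V)$. Let $u$ be a positive multiple of $(D_{i,Y}\cdot C)_{0\le i\le k}$ with integer entries.

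\medskip
\emph{Step 2. We construct a klt pair with a $\Gm$-action.}
Let $V_0$ be an affine neighbourhood of $\pi(C)$, and let $Y_0$ be its inverse image. The ring
$$
R=\bigoplus_{m\in\Z^{k+1}}R_m,\qquad R_m=H^0(Y_0,D[m]_Y)\,\chi^m,
$$
is normal. It is finitely generated because $Y$ is of Fano type over $V$. Put $U=\Spec R$, which has dimension $d+k+1$. The $D_{i,Y}$ define a $\Gm^{k+1}$-torsor over the smooth locus of $Y_0$. Its ring of functions is $R$, and it is quasi-affine since $A_Y$ is ample on $Y_0$. So it is an open subset of $U$ whose complement has codimension at least two.

Let $B_U$ be the closure of the pullback of $B_Y$. Define $K_U$ using the invariant volume form of the torus. Then $K_U+B_U$ is the pullback of $K_V+B_V$. Thus $(U,B_U)$ is crepant birational to the product of $(V_0,B_V)$ and $(\PP^1)^{k+1}$ with its toric boundary. Consequently, if $w$ is a valuation with centre on $U$ and $v$ is its restriction to $\C(X)$, then
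\begin{equation}\label{e-restrict}
a(w,U,B_U)\ge a(v,V,B_V)\ge a(v,X,B).
\end{equation}
A non-trivial $w$ of log discrepancy zero would be a toric valuation over the generic point of $V$. Such a valuation has no centre on $U$, because the generic fibre of $U\to V_0$ is the torus. So $(U,B_U)$ is klt.

Let $\Gm$ act on $R_m$ with weight $u\cdot m$. Suppose $u\cdot m\ne0$. One of $\pm D[m]_Y$ is negative on $C$, so every element of $R_mR_{-m}\subseteq\mathcal O(V_0)$ vanishes at $\pi(C)$. Hence the functions of non-zero weight generate a proper ideal. That is, the action has a fixed point.

\medskip
\emph{Step 3. We apply Theorem \ref{t-torus}.}
Let $w$ be given by that theorem for the number $-\theta$. Its restriction $v$ is integral, and \eqref{e-restrict} gives the bound on $a(v,X,B)$. Define $c$ by $c\cdot m=v(D[m])-w(\chi^m)$. Since the $D_i$ are Cartier on $X$, we have $c\in\theta u+\Z^{k+1}$. As $w\ge0$ on $R$,
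\begin{equation}\label{e-sub}
c\cdot m\le v(h)+v(D[m])\qquad\text{for all }0\ne h\in H^0(Y_0,D[m]_Y).
\end{equation}
This applies to all $h\in H^0(X,D[m])$. So $c\cdot m\le\sigma_v(D[m])$ when $m$ is rational and $D[m]$ is big. Taking limits gives the second claim.

If $m$ is integral with $u\cdot m>0$, then a multiple of $D[m]_Y$ is base point free on $Y_0$. In this case \eqref{e-sub} gives $c\cdot m\le v(D[m])-v(D[m]_Y)$. By linearity and continuity, this holds for all real $m$ with $u\cdot m\ge0$. Taking $m=-(\lambda,\alpha)$, we obtain
$$
c\cdot(\lambda,\alpha)\ge v(P_\lambda)-v(P_{\lambda,Y})=\sigma_v(P_\lambda),
$$
which is the last claim.
\end{proof}

\subsection{Limits of vanishing orders}
The next lemma restricts the values that Proposition \ref{p-cover} can produce.

\begin{lem}\label{l-limits}
Let $d,l$ be natural numbers. For each $n$, let $W_n$ be a smooth projective variety of dimension $d$, and let $G_n$ be a big $\R$-divisor of degree at most $l$ with respect to some very ample divisor. Consider the limits $\lim_n\sigma_{v_n}(G_n)$, where the $v_n$ are integral valuations with $a(v_n,W_n,0)\le l$. The set of these limits satisfies the ascending chain condition. In particular, it is countable.
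\end{lem}
\begin{proof}
Suppose that $0<s_1<s_2<\cdots$ are such limits, and let $h$ be any natural number. For large $n$ there are $0\le G\sim_\R G_n$ and integral valuations $v_1,\dots,v_h$ of log discrepancy at most $l$, with each $v_i(G)$ as close to $s_i$ as we wish.

Choose a closed point in the centre of each $v_i$. A general linear projection $W_n\to\PP^d$ is \'etale at these points, and their fibres contain no other points of $\Supp G$. Pushing $G$ forward and restricting the $v_i$ therefore preserves $\deg G$, the $v_i(G)$ and the log discrepancies. So we may assume that $W_n=\PP^d$ and that all the centres meet $\A^d$.

Put $q=2l+1$. For $\gamma\in(\C[s]_{<q})^d=\A^{dq}$ and a polynomial $\varphi$, let $w_\gamma(\varphi)$ be the order in $s$ of $\varphi(\gamma+s^qz)$, where $z$ is a vector of indeterminates. This is the valuation of a cylinder of arcs of codimension $dq$, so its log discrepancy is at most $dq$ \cite{ELM}.

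Write $v_i=b\ord_E$. On a resolution, take an arc meeting $E$ with order $b$ at a general point, and let $\gamma_i$ be its image in $\A^d$ modulo $s^q$. The Jacobian of the resolution has order at most $l-b$ along this arc. By Hensel's lemma, every arc congruent to $\gamma_i$ modulo $s^q$ lifts to an arc meeting $E$ with order $b$ at the same point. Hence $w_{\gamma_i}(G)=v_i(G)$.

Put $t_j=\frac12(s_j+s_{j+1})$, and choose integers $m_j>4dq/(s_{j+1}-s_j)$, independent of $h$. By \eqref{e-mult},
$$
w_{\gamma_j}(\mathcal J(m_jG))<m_jt_j,\qquad w_{\gamma_i}(\mathcal J(m_jG))>m_jt_j\quad\text{for }j<i\le h.
$$
By \ref{ss-mult}, $\mathcal J(m_jG)$ is generated by polynomials $\varphi$ of degree at most $m_jl$. So a suitable coefficient of some $\varphi(\gamma+s^qz)$ is a polynomial $g_j$ on $\A^{dq}$, of degree at most $m_jl$, which vanishes at $\gamma_i$ for $i>j$ but not at $\gamma_j$. The ideals $(g_1,\dots,g_j)$ then form a strictly increasing chain of length $h$. By Seidenberg's theorem \cite{Seidenberg}, the length of such a chain is bounded in terms of the number of variables and the sequence of degree bounds $(m_jl)_j$. This is a contradiction for large $h$.
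\end{proof}

\subsection{Uniform termination with scaling}
We now combine the last two results.

\begin{prop}\label{p-walls}
In the set-up \ref{ss-setup}, there is a fixed $h$ such that every sequence of walls $\lambda_1,\lambda_2,\dots$ with $\lambda_{j+1}\le\frac12\lambda_j$ has at most $h$ terms.
\end{prop}
\begin{proof}
\emph{Step 1. We pass to a resolution.}
Since $(X,A)$ is bounded, there are a resolution $W\to X$ and a very ample $A_W$ of bounded degree such that $A_W$ minus the pullback of $A$ is ample. For $\lambda\in(0,1]$, write $P_\lambda\equiv K_X+B$ with $(X,B)$ $\eps$-lc. Let $E$ be the ramification divisor of a finite linear projection $X\to\PP^d$. The ramification divisor of $W\to\PP^d$ is effective, so
$$
a(v,W,0)\le a(v,X,B)+v(B+E).
$$
By Lemma \ref{l-deg}(1), there is thus a fixed $l$ such that all the valuations given by Proposition \ref{p-cover} satisfy $a(v,W,0)\le l$ and $\sigma_v(D_i)\le l$.

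\medskip
\emph{Step 2. We show that each wall changes a vanishing order by a fixed amount.}
We claim that there is a fixed $\eta>0$ such that each wall $\lambda$ admits a valuation $v$ with $a(v,W,0)\le l$ and
\begin{equation}\label{e-jump}
\sigma_v(P_{\lambda/2})-\sigma_v(P_\lambda)>\eta .
\end{equation}
Suppose not. For each $n$, take data as in \ref{ss-setup} and a wall $\lambda$ for which the claim fails with $\eta=\frac1n$. Let $v$ and $c$ be given by Proposition \ref{p-cover} for some $\theta$, and put $c'=(c_1,\dots,c_k)$. We have $c_0\le\sigma_v(A)=0$ and $\sigma_v(P_{\lambda/2})\ge\sigma_v(P_\lambda)-\frac\lambda2c_0$. Therefore
\begin{equation}\label{e-close}
0\le\alpha\cdot c'-\sigma_v(P_\lambda)=-\lambda c_0\le\tfrac2n .
\end{equation}
Since $c_i\le l$ and $\alpha\cdot c'\ge0$, the vector $c'$ lies in a fixed compact set.

Let $\Omega_n$ be the closure of the set of these vectors as $\theta$ varies. Its image in $\R^k/\Z^k$ is a circle subgroup. After passing to a subsequence, the $\Omega_n$ converge in the Hausdorff metric to a compact set $\Omega$. The image of $\Omega$ is a limit of circle subgroups, each of diameter at least $\frac12$. So it is a non-trivial closed connected subgroup, and it contains a circle subgroup. Hence $\Omega$ contains uncountably many points of some line with rational direction.

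The function $c'\mapsto\alpha\cdot c'$ is injective on this line, because the $\alpha_i$ are linearly independent over $\Q$. So it takes uncountably many values on $\Omega$. By \eqref{e-close}, each of these values is a limit of numbers $\sigma_v(P_\lambda)$. This contradicts Lemma \ref{l-limits}, applied to the pullbacks of the $P_\lambda$ to the resolutions $W$.

\medskip
\emph{Step 3. We count the changes of a multiplier ideal.}
Fix an integer $m\ge l/\eta$. For $\lambda\in(0,1]$, let $J_\lambda\subseteq\mathcal O_W$ be the ideal of functions $\varphi$ with $v(\varphi)>m\sigma_v(P_\lambda)-a(v,W,0)$ for all non-trivial $v$. These ideals decrease as $\lambda$ decreases.

Since $P_\lambda$ has a semi-ample positive part, $J_\lambda=\mathcal J(mG)$ for a general effective $\R$-divisor $G$ equivalent to the pullback of $P_\lambda$. For any given $v$, we may also assume $v(G)=\sigma_v(P_\lambda)$. So \eqref{e-mult} and \eqref{e-jump} show that $J_{\lambda/2}\subsetneq J_\lambda$ for every wall $\lambda$.

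By \ref{ss-mult}, there is a fixed $l'$ such that all the sheaves $J_\lambda\otimes\mathcal O_W(l'A_W)$ are globally generated. Hence there are at most $h^0(l'A_W)$ successive strict inclusions, and this number is bounded.
\end{proof}

\begin{prop}\label{p-key}
In the set-up \ref{ss-setup}, there are a number $\lambda>0$ belonging to a fixed finite set and a nef model $Y$ of $P_\lambda$ such that $D_Y$ is nef.
\end{prop}
\begin{proof}
Let $Y$ be a nef model of $P_\lambda$. By Lemma \ref{l-big} and the remark following it, Proposition \ref{p-gap} applies on $Y$. Moreover, $cA'-A_Y$ is ample for some $c$ bounded in terms of $\lambda$ and the fixed data, by Lemma \ref{l-deg}(2). So there is $g(\lambda)\in(0,\lambda)$, depending only on $\lambda$ and the fixed data, with the following property: if $P_{\mu,Y}$ is nef for some $0\le\mu\le g(\lambda)$, then $D_Y$ is nef.

Define $\lambda_0=1$ and $\lambda_{j+1}=\frac12g(\lambda_j)$. Let $Y_j$ be a nef model of $P_{\lambda_j}$. If $D_{Y_j}$ is not nef, then the least $\mu\ge0$ with $P_{\mu,Y_j}$ nef lies in $(2\lambda_{j+1},\lambda_j]$. By \ref{ss-val}, $Y_j$ is a nef model of $P_\mu$, so $\mu$ is a wall. By Proposition \ref{p-walls}, this cannot happen for all $j=0,\dots,h$.
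\end{proof}

\subsection{Proof of \ref{t-zar}}
The induction on polytopes below goes back to Shokurov; compare \cite[Lemma 7.1]{BCHM}.

\begin{proof}[Proof of Theorem \ref{t-zar}]
We use induction on $\dim\Pi$. By compactness, it is enough to fix $\alpha\in\Pi$ and prove the statement for $\beta$ in some fixed neighbourhood of $\alpha$ in $\Pi$.

\medskip
\emph{Step 1. We make $D=D(\alpha)$ nef.}
Consider the smallest rational linear subspace containing $\alpha$. Its intersection with $\R_{\ge0}^k$ is a neighbourhood of $\alpha$ in the subspace. So $\alpha=\sum\alpha_j'm_j$, where $m_j\in\Z_{\ge0}^k$ and the $\alpha'_j>0$ are linearly independent over $\Q$. Thus the $D(m_j)$ satisfy \ref{ss-setup}.

Let $\lambda$ and $Y$ be given by Proposition \ref{p-key}; if $\alpha=0$, take $\lambda=1$ and $Y=X$. Let $A'$ and $I$ be given by Lemma \ref{l-big}. The $D_{i,Y}$ have bounded degree with respect to $A'$. By Lemma \ref{l-rays}(2) on $Y$, we have $D_Y=\sum\nu_jM_j$, where the $M_j$ are boundedly many nef Cartier divisors of bounded degree and the $\nu_j>0$ lie in a fixed finite set. This already settles the case $\beta=\alpha$, and hence the case $\dim\Pi=0$.

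Put $\Pi'=\alpha+s(\Pi-\alpha)$. By Lemma \ref{l-deg}(2), we can fix $s\in(0,1)$ so that $D+\lambda A-D(\beta)$ is ample for all $\beta\in\Pi'$. Then $X\bir Y$ is $D(\beta)$-non-positive. So $D(\beta)_Y$ is $\frac\eps2$-adjoint, and it has the same positive parts as $D(\beta)$.

\medskip
\emph{Step 2. We study the effect of adding multiples of $D_Y$.}
Fix $c$ with $c\nu_j>2d$ for all $j$. We claim that for $\beta\in\Pi'$, the numbers $\sigma_v(D(\beta)_Y+c'D_Y)$ do not depend on $c'\ge c$.

For $\eta>0$, write $D(\beta)_Y+\eta A'\equiv K_Y+B$, where $(Y,B)$ is klt and $B$ contains an ample part. By \cite{BCHM}, there is a terminating MMP on $K_Y+B+cD_Y$. By the bound on lengths of extremal rays, all the $M_j$ are trivial on each ray contracted, so they remain nef and Cartier. The output is therefore a nef model of $K_Y+B+c'D_Y$ for every $c'\ge c$, and the associated exceptional divisor does not depend on $c'$. Letting $\eta\to0$ proves the claim.

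\medskip
\emph{Step 3. We apply induction.}
For each facet $\Pi''$ of $\Pi'$, apply the induction hypothesis to $Y$, $A'$, the divisors $ID_{i,Y}$ and the polytope $\frac1I(\Pi''+c\alpha)$. For $\beta\in\Pi''$, we get a positive part $\sum\mu_jN_j$ of $D(\beta+c\alpha)_Y$, where the pushdown of $\sum N_j$ to $Y$ has bounded degree. Work on a common resolution of $X$ and $Y$. By Step 2, for every $c'\ge c$ the divisor
$$
\sum\mu_jN_j+(c'-c)\sum\nu_jM_j
$$
is a positive part of $D(\beta+c'\alpha)_Y$.

The top self-intersection of the nef divisor $p^*A+\sum N_j+\sum M_j$ is at most the volume of its pushdown to $Y$. This is bounded by Lemma \ref{l-proj}(1). So the theorem holds at all points $(\beta+c'\alpha)/(1+c')$ with $\beta\in\partial\Pi'$ and $c'\ge c$. Together with $\alpha$, these points fill the neighbourhood $\alpha+\frac1{1+c}(\Pi'-\alpha)$.
\end{proof}

\section{\bf Boundedness of rationally connected fibrations}

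\subsection{From decompositions to embeddings}\label{ss-embed}
Suppose that the conclusion of Theorem \ref{t-dec} holds for $X\to Z$ and $H$. The divisor $\sum N_j$ is nef, and it is ample over $Z$. So $G=f^*A+\sum N_j$ is ample. There is a klt pair with $K_X+B\equiv f^*A+\frac12G$, and then $2G-(K_X+B)$ is ample. By \ref{ss-known}(4), a fixed multiple $A_X$ of $G$ is very ample. Its degree is bounded, and $A_X-f^*A$ and the $A_X-N_j$ are nef. After discarding the numerically trivial $N_j$, at most $l$ remain, since each satisfies $G^{d-1}\cdot N_j\ge1$.

\subsection{Proof of \ref{t-dec}}
We write $F$ for the pullback of $A$ to any variety over $Z$.

\begin{proof}[Proof of Theorem \ref{t-dec}]
We use induction on $d$, the case $d=0$ being trivial.

\medskip
\emph{Step 1. We treat the case where $f$ is birational.}
By Lemma \ref{l-FT}, $X$ is bounded and of Fano type over $Z$. In particular, its Picard number is bounded. The nef cone of $X$ over $Z$ is rational polyhedral and is generated by relatively semi-ample classes. So $H$ lies in the relative interior of a cone spanned by boundedly many of its edges. Each of these edges defines a contraction $X\to X_j/Z$ with $\rho(X_j/Z)=1$.

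By Lemma \ref{l-FT}(1), $F$ is $\delta$-adjoint on $X_j$ for a fixed $\delta>0$. By Lemma \ref{l-FT}(2), $X_j$ has a very ample divisor $N_j$ with $N_j^d$ bounded and $N_j-F$ nef. Pulling back to $X$, we get $H+f^*Q\equiv\sum\mu_jN_j$ for some $Q$ and $\mu_j>0$. Since $F^{d-1}\cdot N_j\le N_j^d$, the pushdown of $F+\sum N_j$ to $Z$ has bounded degree. So $(F+\sum N_j)^d$ is bounded, by Lemma \ref{l-proj}(1).

From now on $\dim Z<d$. Adding a multiple of $F$, we assume that $H$ is ample.

\medskip
\emph{Step 2. We construct a Fano type fibration.}
Let $X'\to X$ be a $\Q$-factorial terminal model of a small $\Q$-factorialisation of $X$. The crepant pullback to $X'$ of every boundary on $X$ is effective, so $F$ is $\eps$-adjoint on $X'$. Let $H'$ be the pullback of $H$.

The general fibres of $X'\to Z$ are terminal, rationally connected and of positive dimension. So $K_{X'}$ is not pseudo-effective over $Z$. Let $s>0$ be the least number such that $K_{X'}+sH'$ is pseudo-effective over $Z$. By \cite{BCHM}, this divisor has a good minimal model $X_1$ over $Z$. Thus there is a contraction $g\colon X_1\to T/Z$ with $\dim T<d$ and
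$$
K_{X_1}+sH_1\sim_\R g^*H_T,
$$
where $H_1$ is the pushdown of $H'$ and $H_T$ is ample over $Z$. In particular, $-K_{X_1}$ is big over $T$.

By Lemma \ref{l-push}, $F$ is $\frac\eps2$-adjoint on $X_1$. By Lemma \ref{l-FT}(1), it is $\delta$-adjoint on $T$ for a fixed $\delta>0$. The general fibres of $T\to Z$ are rationally connected. So by induction, $H_T$ is numerically a positive combination $\sum\nu_jM_j$ of nef Cartier divisors, up to a pullback from $Z$. By \ref{ss-embed}, there are boundedly many $M_j$, and there is a very ample $A_T$ of bounded degree with $A_T-F$ and the $A_T-M_j$ nef. Lemma \ref{l-FT}(2) now gives a very ample $A_1$ of bounded degree on $X_1$ with $A_1-g^*A_T$ nef.

\medskip
\emph{Step 3. We find a bounded small modification of $X'$.}
Let $E_i$ be the divisors contracted by $X'\bir X_1$. Take an $\eps$-lc pair $(X',B')$ whose log canonical class is $F$ plus a small multiple of an ample class. By Lemma \ref{l-push}, its pushdown $(X_1,B_1)$ is klt. Since $K_{X'}+B'$ is nef,
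$$
a(E_i,X_1,B_1)\le a(E_i,X',B')\le1.
$$
By \cite[Corollary 1.4.3]{BCHM}, there is a birational contraction $\pi\colon X_2\to X_1$ extracting exactly the $E_i$, with $X_2$ $\Q$-factorial. The map $X'\bir X_2$ is an isomorphism in codimension one over $Z$. So $F$, and hence $\pi^*A_1$, is $\frac\eps2$-adjoint on $X_2$.

By Lemma \ref{l-FT}(2), $X_2$ has a very ample $A_2$ of bounded degree with $A_2-\pi^*A_1$ nef. The degree of $K_{X_2}$ is then bounded from both sides, and Lemma \ref{l-proj}(3) bounds the degree of $\sum E_i$. Apply Lemma \ref{l-big} with $D=F$, $\lambda=1$ and $Y=X_2$. It gives a fixed $I$ such that $IK_{X_2}$ and the $IE_i$ are Cartier.

\medskip
\emph{Step 4. We decompose $H$ on $X_2$.}
Let $H_2$ be the birational transform of $H'$. Since $X_1$ is a minimal model,
$$
sH_2+F\sim_\R(F-K_{X_2})+\pi^*g^*H_T+\sum e_iE_i
$$
with $e_i\ge0$. The divisor $F-K_{X_2}$ is pseudo-effective because $F$ is adjoint. List the divisors
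$$
F,\quad I(F-K_{X_2}),\quad\pi^*g^*M_j,\quad IE_i
$$
as $D_1=F,D_2,\dots,D_k$. They are pseudo-effective Cartier divisors of bounded degree. Repeating $F$ if necessary, we may assume that $k$ is fixed.

We are free to add to $H$ a pullback from $Z$, and to rescale it. Doing so, we get $H_2\equiv\sum b_iD_i$ with $b_i\ge0$. Increasing $b_1$, we may assume that $H$ is ample on $X$. By Lemma \ref{l-deg}(2), there is a fixed $t>0$ such that all the $F+tD_i$ are $\frac\eps4$-adjoint. Rescale $H$ so that $\sum b_i=t$.

\medskip
\emph{Step 5. We return to $X$.}
The class of $F+H_2$ is a convex combination of the $F+tD_i$. By Theorem \ref{t-zar}, it has a positive part $\sum\mu_jN_j$ on a resolution $p\colon W\to X_2$, with $(p^*A_2+\sum N_j)^d$ bounded. We may assume that $W$ dominates $X'$.

Since $X_2\bir X'$ is an isomorphism in codimension one and $F+H'$ is nef, $X'$ is a nef model of $F+H_2$. So $\sum\mu_jN_j$ is numerically the pullback of $F+H$ from $X$. As the $N_j$ are nef, each of them is numerically trivial over $X$.

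It follows that each $N_j$ is the pullback of a Cartier divisor on $X$. Indeed, $X$ carries a klt pair, so an MMP over $X$ leads from $W$ to a small $\Q$-factorialisation of $X$, which is of Fano type over $X$. The divisor $N_j$ descends as a Cartier divisor along every contraction involved, by the contraction theorem.

Thus $H+F\equiv\sum\mu_jN_j$ on $X$. Finally, $A_2-F$ is nef, so $(F+\sum N_j)^d\le(p^*A_2+\sum N_j)^d$ is bounded.
\end{proof}

\subsection{Proofs of \ref{t-gen}, \ref{t-main}, \ref{t-log} and \ref{c-MP}}

\begin{proof}[Proof of Theorem \ref{t-gen}]
By \ref{ss-adj}, $f^*L$ is $\frac\eps2$-adjoint. An extremal curve on which $f^*L$ is negative is not contracted by $f$. So $L+2dA$ is nef, by \eqref{e-length}. By Lemma \ref{l-proj}(2), $cA-L$ is nef for $c=(2d+1)r$. Hence $f^*(cA)$ is $\frac\eps2$-adjoint.

Apply Theorem \ref{t-dec} and \ref{ss-embed}, with $cA$ in place of $A$ and with any ample $H$. We obtain a very ample $A_X$ of bounded degree such that $A_X-f^*L$ is nef. The degree of $M$ is non-negative, so by Lemma \ref{l-proj}(3),
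$$
\delta\deg(\Supp\Delta)\le\deg(B+M)=\deg f^*L-\deg K_X\le(d+2)A_X^d .
$$
Thus both $X$ and $\Supp\Delta$ have bounded degree in the embedding given by $A_X$. This proves that the $(X,\Delta)$ are log bounded.
\end{proof}

\begin{proof}[Proofs of Theorems \ref{t-main} and \ref{t-log} and of Corollary \ref{c-MP}]
Given a $(d,r,\eps)$-rationally connected fibration, take the nef divisor $M=f^*A-(K_X+B)$ on $X$ as nef part. Then $(X,B+M)$ satisfies the assumptions of Theorem \ref{t-gen} with $L=A$. This proves Theorem \ref{t-log}. Theorem \ref{t-main} is the case $\Delta=0$, and Corollary \ref{c-MP} is the case where moreover $Z$ is a point.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Alexeev} V. Alexeev, \emph{Boundedness and $K^2$ for log surfaces}, Internat. J. Math. 5 (1994).

\bibitem{B-BAB} C. Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. 193 (2021).

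\bibitem{B-FT} C. Birkar, \emph{Boundedness of Fano type fibrations}, Ann. Sci. \'Ec. Norm. Sup\'er. 57 (2024).

\bibitem{B-sing} C. Birkar, \emph{Singularities on Fano fibrations and beyond}, arXiv:2305.18770.

\bibitem{BCHM} C. Birkar, P. Cascini, C. Hacon, J. M$^{\rm c}$Kernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).

\bibitem{BDS} C. Birkar, G. Di Cerbo, R. Svaldi, \emph{Boundedness of elliptic Calabi-Yau varieties with a rational section}, arXiv:2010.09769.

\bibitem{DL} J. Denef, F. Loeser, \emph{Germs of arcs on singular algebraic varieties and motivic integration}, Invent. Math. 135 (1999).

\bibitem{Drinfeld} V. Drinfeld, \emph{On the Grinberg-Kazhdan formal arc theorem}, arXiv:math/0203263.

\bibitem{ELM} L. Ein, R. Lazarsfeld, M. Musta\c{t}\u{a}, \emph{Contact loci in arc spaces}, Compos. Math. 140 (2004).

\bibitem{Fujino} O. Fujino, \emph{Fundamental theorems for the log minimal model program}, Publ. Res. Inst. Math. Sci. 47 (2011).

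\bibitem{FH} O. Fujino, K. Hashizume, \emph{Adjunction and inversion of adjunction}, Nagoya Math. J. 249 (2023).

\bibitem{HW} C. Hacon, P. Wang, \emph{Termination of the K\"ahler MMP with scaling}, arXiv:2611.29683.

\bibitem{HJ} J. Han, C. Jiang, \emph{Birational boundedness of rationally connected log Calabi-Yau pairs with fixed index}, arXiv:2204.04946.

\bibitem{HQZ} J. Han, L. Qi, Z. Zhuang, \emph{Boundedness in general type MMP}, arXiv:2506.20183.

\bibitem{JJZ} X. Jiang, J. Jiao, M. Zhu, \emph{Boundedness of polarized log Calabi-Yau fibrations with bounded bases}, arXiv:2504.05243.

\bibitem{JLR} E. Jovinelly, B. Lehmann, E. Riedl, \emph{Free curves and fundamental groups}, arXiv:2510.27031.

\bibitem{Kim} D. Kim, \emph{On diminished multiplier ideal and the termination of flips}, arXiv:2405.11902.

\bibitem{Kollar-ebpf} J. Koll\'ar, \emph{Effective base point freeness}, Math. Ann. 296 (1993).

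\bibitem{Kollar-Seifert} J. Koll\'ar, \emph{Seifert $\Gm$-bundles}, arXiv:math/0404386.

\bibitem{Landi} A. Landi, \emph{Minimal log discrepancies are lower semicontinuous and bounded}, arXiv:2611.30971.

\bibitem{Laz} R. Lazarsfeld, \emph{Positivity in algebraic geometry II}, Springer, 2004.

\bibitem{LX} C. Li, C. Xu, \emph{Stability of valuations and Koll\'ar components}, J. Eur. Math. Soc. 22 (2020).

\bibitem{LZ} C. Li, Z. Zhou, \emph{Minimal log discrepancy and orbifold curves}, preprint, 2025.

\bibitem{MP} J. M$^{\rm c}$Kernan, Yu. Prokhorov, \emph{Threefold thresholds}, Manuscripta Math. 114 (2004).

\bibitem{Nakayama} N. Nakayama, \emph{Zariski-decomposition and abundance}, MSJ Memoirs 14, 2004.

\bibitem{OAI} OpenAI, \emph{Minimal models and Mori fibre spaces for generalized log canonical $\Q$-pairs}, preprint, github.com/openai/math, 2026.

\bibitem{Seidenberg} A. Seidenberg, \emph{On the length of a Hilbert ascending chain}, Proc. Amer. Math. Soc. 29 (1971).

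\bibitem{XZ} C. Xu, Z. Zhuang, \emph{Uniqueness of the minimizer of the normalized volume function}, Camb. J. Math. 9 (2021).

\bibitem{FXu} F. Xu, \emph{On the cone conjecture and boundedness of rationally connected pairs}, arXiv:2612.18546.

\bibitem{Zhang} Q. Zhang, \emph{Rational connectedness of log $\Q$-Fano varieties}, J. Reine Angew. Math. 590 (2006).

\end{thebibliography}

\end{document}
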